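\documentclass[letterpaper,11pt]{scrartcl}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,booktabs,cite,hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{cor}{Corollary}
\newtheorem{lem}{Lemma}

\newcommand{\M}{\mathcal{M}}
\newcommand{\N}{\mathcal{N}}
\newcommand{\B}{\mathcal{B}}
\newcommand{\C}{\mathcal{C}}
\newcommand{\rr}{\mathbb{R}}
\newcommand{\tO}{\widetilde{O}}
\newcommand{\Relax}{\textsc{Relax}}
\newcommand{\Scan}{\textsc{Scan}}
\newcommand{\Solve}{\textsc{Solve}}

\title{The Query Complexity of Matroid Bases with Prescribed Intersection Size}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Let two matroids of rank at most $r$ be given on the same $n$ elements, each with real element costs. Problem $(P_{=k})$ asks for a cheapest pair of bases, one from each matroid, that share exactly $k$ elements. Lendl, Peis, and Timmermans solved it for all $k$ in strongly polynomial time. The best known bound is $O(nr^2)$ independence queries.

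Our main result is a randomized strongly polynomial algorithm that solves $(P_{=k})$ for all $k$ with $\tO(nr)$ independence queries. We also prove that $\Omega(nr)$ queries are necessary. The algorithm rests on a method for finding shortest paths in an exchange graph with $\tO(n)$ queries.

For a single $k$ and integer costs bounded by $W$, we show that $\tO(nr^{2/3}\log W)$ independence queries suffice. Both upper bounds carry over to weighted matroid intersection, and the second improves the best known bound even in the unweighted case.
\end{abstract}

\section{Introduction}

A matroid $\M=(E,\B)$ consists of a finite ground set $E$ and a nonempty family $\B$ of \emph{bases} with the following exchange property: for $X,Y\in\B$ and $f\in X\setminus Y$, some $e\in Y\setminus X$ satisfies $X-f+e\in\B$. Subsets of bases are called \emph{independent}. Algorithms usually see a matroid through an oracle that tests independence, and they are compared by the number of queries they make. The greedy algorithm finds a cheapest basis with $|E|$ queries. Much less is known about the number of queries needed when the bases of two matroids have to be coordinated. In this paper we determine this number, up to logarithmic factors, for the problem of computing the whole trade-off between the cost of two bases and their overlap.

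\paragraph{The model.}
Let $\M_1=(E,\B_1)$ and $\M_2=(E,\B_2)$ have ranks $r_1$ and $r_2$, and put $n=|E|\ge2$ and $r=\max\{r_1,r_2\}\ge1$. For costs $c_1,c_2\colon E\to\rr$, problem $(P_{=k})$ is
\begin{align*}
\min\ & c_1(X)+c_2(Y)\\
\text{s.t. } & X\in\B_1,\quad Y\in\B_2,\quad |X\cap Y|=k.
\end{align*}
The versions with an inequality are $(P_{\le k})$ and $(P_{\ge k})$. For integer costs, $W\ge2$ is a bound on their absolute values. The notation $\tO$ hides factors polynomial in $\log n$. Our algorithms are randomized. Their output is always correct, and the bounds hold in expectation.

\paragraph{Related literature on $(P_{=k})$ and matroid intersection.}
Lendl, Peis, and Timmermans~\cite{LPT} introduced these problems as a generalization of the recoverable robust matroid basis problem. Their main theorem is a primal-dual algorithm that solves $(P_{=k})$ for all $k$ with at most $n^2$ updates, each made on an exchange graph with $O(nr)$ arcs. Iwamasa and Takazawa~\cite{IT} obtained $O(nr^2)$ queries, even for valuated matroids.

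The case $k=r_1=r_2$ is weighted matroid intersection. There, too, the best strongly polynomial bound is $O(nr^2)$~\cite{Frank,BCG}; see~\cite[Table~1]{EN}. For integer weights, Ene and Nguyen~\cite{EN} recently achieved $\tO(nr\log W)$ independence queries. In the unweighted case, one augmenting path can be found with $\tO(n\sqrt r)$ queries~\cite{BBMN}, and Blikstad~\cite{Bli} solved the whole problem with $\tO(nr^{3/4})$ queries. With the stronger rank oracle, the known bounds are $\tO(n\sqrt r)$ without weights~\cite{CLSSW} and $\tO(nr^{3/4}\log W)$ with weights~\cite{Tu}.

\paragraph{Our contribution.}
In Section~\ref{sec:red} we express the algorithm of~\cite{LPT} as a sequence of $O(r)$ shortest path computations. In Section~\ref{sec:main} we perform each of them with $\tO(n)$ independence queries, for arbitrary real costs. This gives our main result, Theorem~\ref{thm:main}: all problems $(P_{=k})$ can be solved with $\tO(nr)$ queries in total. Section~\ref{sec:lower} proves a lower bound of $\Omega(nr)$ for this task.

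A single value of $k$ is easier. In Section~\ref{sec:single} we solve $(P_{=k})$ for integer costs with $\tO(nr^{2/3}\log W)$ independence queries, or with $\tO(n\sqrt r\log W)$ rank queries. Finally, Section~\ref{sec:app} applies the results to recoverable robust bases and to matroid intersection. For matroid intersection the improvements are as follows.

\begin{center}
\begin{tabular}{llll}
\toprule
Weights & Oracle & Previous bound & New bound\\
\midrule
real & independence & $O(nr^2)$~\cite{Frank,BCG} & $\tO(nr)$\\
integer & independence & $\tO(nr\log W)$~\cite{EN} & $\tO(nr^{2/3}\log W)$\\
none & independence & $\tO(nr^{3/4})$~\cite{Bli} & $\tO(nr^{2/3})$\\
integer & rank & $\tO(nr^{3/4}\log W)$~\cite{Tu} & $\tO(n\sqrt r\log W)$\\
\bottomrule
\end{tabular}
\end{center}

The work done outside the oracle is polynomial. We optimize neither this work nor the powers of $\log n$, which are large. We do not know whether the bounds for a single $k$ are tight, or whether randomization can be avoided.

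\section{Reduction of $(P_{=k})$ to shortest paths}\label{sec:red}

This section recalls the primal-dual method of~\cite{LPT}, with the dual steps between two augmentations merged into one, as in~\cite{IT}. An \emph{exchange pair} of a basis $B$ is a pair $(e,f)$ with $e\notin B$ and $f\in B$ such that $B-f+e$ is a basis. We use the following standard facts about $w$-minimum bases; see~\cite{Frank} and~\cite[Chapters 39--41]{Sch}.
\begin{itemize}
\item[(F1)] $B$ is $w$-minimum if and only if $w(e)\ge w(f)$ for all its exchange pairs $(e,f)$.
\item[(F2)] Let $B$ be $w$-minimum, and let $(e_1,f_1),\dots,(e_l,f_l)$ be disjoint exchange pairs with $w(e_i)=w(f_i)$. Suppose no $(e_i,f_j)$ with $i<j$ is an exchange pair with $w(e_i)=w(f_j)$. Then making all $l$ exchanges gives a $w$-minimum basis.
\item[(F3)] Let $B$ be $w$-minimum among the bases contained in $S$, and let $e\notin S$. Deleting from $B+e$ a heaviest element of its circuit gives a basis that is $w$-minimum among those contained in $S+e$.
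\end{itemize}

\paragraph{An optimality condition.}
For $p\colon E\to\rr$ put $w_1=c_1-p$ and $w_2=c_2+p$. We call $(X,Y,p)$ \emph{extreme} if
\begin{itemize}
\item[(i)] $X$ is $w_1$-minimum in $\M_1$ and $Y$ is $w_2$-minimum in $\M_2$, and
\item[(ii)] $p=\min p$ on $X\setminus Y$ and $p=\max p$ on $Y\setminus X$.
\end{itemize}
In this case $(X,Y)$ is optimal for $k=|X\cap Y|$. Indeed, a feasible pair $(X',Y')$ has cost
\[
w_1(X')+w_2(Y')+p(X'\setminus Y')-p(Y'\setminus X'),
\]
and $(X,Y)$ minimizes each of the four terms.

\paragraph{The auxiliary digraph.}
An extreme triple defines a digraph $D$ on $E$. It has
\begin{itemize}
\item a red arc $(e,f)$ of length $w_1(e)-w_1(f)$ for each exchange pair $(e,f)$ of $X$, and
\item a blue arc $(f,e)$ of length $w_2(e)-w_2(f)$ for each exchange pair $(e,f)$ of $Y$.
\end{itemize}
The lengths are nonnegative by (F1). Let $\delta(v)$ be the distance from $Y\setminus X$ to $v$, and let $\delta^*$ be the minimum of $\delta$ on $X\setminus Y$. If $\delta^*<\infty$, an \emph{augmentation} consists of the next two steps.

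\paragraph{Dual update:}
Replace $p$ by $p-\min\{\delta,\delta^*\}$. All lengths stay nonnegative, and a shortest path from $Y\setminus X$ to $X\setminus Y$ gets length zero.

\paragraph{Primal update:}
Among the paths of length zero from $Y\setminus X$ to $X\setminus Y$, take one with fewest arcs. Apply its red exchanges to $X$ and its blue exchanges to $Y$.

\begin{lem}\label{lem:aug}
An augmentation yields an extreme triple and increases $|X\cap Y|$ by one. If $\delta^*=\infty$, no pair of bases has a larger intersection than $(X,Y)$.
\end{lem}
\begin{proof}
The dual update preserves (i) by (F1). It preserves (ii) because it subtracts most on $X\setminus Y$ and least on $Y\setminus X$. The chosen path has no shortcut of length zero, so the primal update preserves (i) by (F2). If the path runs from $s$ to $t$, the difference of incidence vectors $\chi_X-\chi_Y$ changes by $\chi_s-\chi_t$. Thus $Y\setminus X$ loses $s$, $X\setminus Y$ loses $t$, and (ii) still holds.

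Now let $\delta^*=\infty$, and let $R$ be the set reachable from $Y\setminus X$. No arc leaves $R$, so by (F1) the basis $X$ maximizes $|X\cap R|$ and $Y$ minimizes $|Y\cap R|$. Hence all bases $X',Y'$ satisfy
$|Y'\setminus X'|\ge|Y'\cap R|-|X'\cap R|\ge|Y\cap R|-|X\cap R|=|Y\setminus X|$.
\end{proof}

\paragraph{Batch queries.}
We cannot afford to construct $D$, so we access it as follows. Let $G$ be a digraph with lengths $\ell\ge0$. A \emph{batch query} specifies vertex sets $U,U'$ and labels $d\colon U\to\rr\cup\{\infty\}$. For every $v\in U'$ it returns
\[
\min\{d(u)+\ell(u,v): u\in U,\ (u,v)\text{ is an arc}\},
\]
together with a minimizing arc. Its \emph{cost} is $|U|+|U'|$. Batch queries may also be made in the reverse digraph. The next lemma uses the binary search of~\cite{CLSSW,Ngu}; Tu~\cite{Tu} used a similar operation with rank oracles.

\begin{lem}\label{lem:batch}
A batch query in $D$ can be answered with $O(\log n)$ independence queries per unit of cost.
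\end{lem}
\begin{proof}
Let $B$ be a basis, and let $S\subseteq E\setminus B$ and $T\subseteq B$ be ordered sets. Call $e\in S$ and $f\in T$ neighbors if $(e,f)$ is an exchange pair. Then $e$ has a neighbor in $Q\subseteq T$ if and only if $(B\setminus Q)+e$ is independent. So binary search finds the first neighbor of each $e\in S$. To find the first neighbor of each $f\in T$, go through $S$ in order, and let each $e$ repeatedly find a neighbor and remove it from $T$. Every search either removes an element of $T$ or finishes an element of $S$.

For arcs of one color, $d(u)+\ell(u,v)$ is a function of $u$ plus a function of $v$. After sorting $U$ by the former, the minimum for $v$ is attained at its first neighbor. The same applies in the reverse digraph.
\end{proof}

Batch queries in $G$ also answer, at the same cost, batch queries in digraphs obtained by taking induced subgraphs, scaling or shifting all lengths, or adding explicitly known arcs.

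We write $G_{\le\lambda}$ for the digraph of arcs of length at most $\lambda$, each given the new length one. A batch query in $G_{\le\lambda}$ can be simulated at $O(\log n)$ times its cost. Sort $U$ by label. One batch query in $G$ with zero labels tells which $v\in U'$ have an arc of length at most $\lambda$ from the first half of $U$. Recurse with these vertices on the first half and with the others on the second half.

\section{A strongly polynomial algorithm with $\tO(nr)$ queries}\label{sec:main}

Throughout this section, $G$ is a digraph on a set $V$ of $N\le n$ vertices, with nonnegative initial labels $d$. The \emph{distance} $\delta(v)$ is the minimum of $d(u)+\ell(P)$ over all $u$ and all $u$--$v$ paths $P$. An arc $(u,v)$ is \emph{tight} if $\delta(v)=\delta(u)+\ell(u,v)$. The operation $\Relax(U,U')$ makes one batch query and replaces each label in $U'$ by the returned value if that is smaller. This preserves $d\ge\delta$. A label is \emph{correct} if it equals the distance.

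\paragraph{Some challenges.}
Dijkstra's algorithm relaxes the arcs leaving one vertex at a time, which costs about $N$ per vertex. To do better, we need to know in advance roughly in which order shortest paths visit the vertices.

Such an order is used as follows. To \emph{sweep} a list $U_1,\dots,U_m$ of nonempty sets, we sweep its first half, relax from the union of the first half to the union of the second half, and sweep the second half. A list with one set is handled by a specified procedure. The relaxations cost $O(\log m\cdot\sum_i|U_i|)$ in total. For all $a<b$, the arcs from $U_a$ to $U_b$ are relaxed after $U_a$ is handled and before $U_b$ is handled. Thus one sweep solves an acyclic instance whose topological order is known. In general there are cycles, and finding a useful order is itself a shortest path problem.

\paragraph{Sketch of the algorithm.}
For bounded distances we build, for $j=0,1,\dots$, a list of overlapping clusters that every walk of length at most $2^j$ passes in increasing order. The lists already built let us compute the distances needed for the next one. Arbitrary real lengths are then reduced to bounded ones.

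Such lists are variants of the padded decompositions of Li~\cite{Li} and the path covers of Haeupler, Jiang, and Saranurak~\cite{HJS1}. The latter authors also reduce shortest paths in general digraphs to acyclic ones by working upward through the scales~\cite{HJS2}. Our search through nested time intervals resembles those of Thorup~\cite{Tho} and Hagerup~\cite{Hag}, and our recursion on length thresholds resembles Tarjan's~\cite{Tar}. Here these tools have to give exact distances without reading the arcs and without any dependence on the size of the lengths.

\subsection{Bounded distances}

In this subsection all lengths are at least one. Put
\[
J=\lceil\log_2(4n^4)\rceil,\quad h=\lceil\log_{3/2}(3n)\rceil+1,\quad q=2hJ,\quad \Lambda=4q(\lceil\log_2n\rceil+1).
\]
A list of sets \emph{covers} a walk if the vertex sequence of the walk can be cut into consecutive segments that lie in sets of strictly increasing index. A \emph{cover of level $j$} is a list $\C_j$ of vertex sets, called clusters, such that
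\begin{itemize}
\item[(C1)] $\C_j$ covers every walk in $G$ of length at most $2^j$, and
\item[(C2)] for all $u,v$ in the same cluster, $G$ has a $u$--$v$ path of length at most $\Lambda2^j$.
\end{itemize}

Suppose that $\C_0,\dots,\C_{j-1}$ are known, where $j\le J$. Let $m_i(v)\ge1$ be the number of clusters of $\C_i$ containing $v$, and let
\[
\mu_j(v)=\prod_{i<j}m_i(v).
\]
We will maintain $\mu_j(V)\le3N$, and the next two lemmas assume this. Obtain $G_j$ from $G$ by adding an arc $(u,v)$ of length $\Lambda2^i$ whenever $u$ and $v$ share a cluster of level $i<j$. By (C2), the vertex sequence of a path in $G_j$ is a subsequence of a walk in $G$ that is no longer. Hence $G_j$ has the same distances as $G$, and (C1) applies to paths in $G_j$ as well.

\begin{lem}\label{lem:scan}
For any $S\subseteq V$ and any nonnegative initial labels, all distances less than $\Lambda2^j$ in $G_j[S]$, or in its reverse, can be computed at cost $\tO(\mu_j(S))$.
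\end{lem}
\begin{proof}
For the reverse digraph we reverse all lists, so consider $G_j[S]$. The procedure $\Scan(i,U,T)$ deals with the interval $I=[T,T+2^i)$.
\begin{enumerate}
\item If no label in $U$ lies in $I$, return. Otherwise the call is \emph{active}.
\item If $i=0$, perform $\Relax(U,U)$ and return.
\item For $T'=T$ and then for $T'=T+2^{i-1}$, do the following. Sweep the nonempty sets $U\cap C$, $C\in\C_{i-1}$, in the order of the cover, handling each by $\Scan(i-1,U\cap C,T')$. Then perform $\Relax(U,U)$.
\end{enumerate}
We call $\Scan(j,S,T)$ for $T=0,2^j,\dots,(\Lambda-1)2^j$.

\emph{Correctness.} Let $P$ be a path of tight arcs in $U$ whose distances all lie in $I$ and whose first label is correct when $\Scan(i,U,T)$ begins. We claim that the call makes all labels on $P$ correct. The call is active. If $i=0$, then $P$ is a single vertex. Otherwise split $P$ into $P'$ and $P''$ according to the two halves of $I$. The path $P'$ has length less than $2^{i-1}$, so it is covered by $\C_{i-1}$. In the first sweep, each of its segments is made correct by induction, and the arc to the next segment is relaxed before that segment is handled. After $\Relax(U,U)$ the first label of $P''$ is correct, and the second sweep treats $P''$ in the same way. This proves the claim.

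Now cut any shortest path according to the top-level intervals. Its first label is correct initially, and every active top-level call ends with $\Relax(S,S)$. So the claim applies to its parts one after another.

\emph{Cost.} A \emph{node} of level $i$ is a choice of one cluster from each of $\C_{j-1},\dots,\C_i$. Its set $U$ is the intersection of these clusters with $S$. The calls belonging to one node have increasing values of $T$, which are multiples of $2^i$. Suppose a node of level $i<j$ is active at $T$. Because of the added arcs, its final $\Relax(U,U)$ brings every label in $U$ below $T+(\Lambda+1)2^i$. Labels never increase, so every node has at most $\Lambda+1$ active calls.

Apart from recursion, an active call costs $O(|U|)$ plus $O(\log n)$ times the total size of its children. An inactive call makes no query. The nodes of level $i$ have total size $\sum_{v\in S}\prod_{l=i}^{j-1}m_l(v)\le\mu_j(S)$. The total cost is therefore $O(\Lambda J\mu_j(S)\log n)$.
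\end{proof}

The next lemma follows by growing balls with Lemma~\ref{lem:scan}. Its proof is in Appendix~\ref{app:split}.

\begin{lem}\label{lem:split}
For nonempty $S\subseteq V$, one can find at expected cost $\tO(\mu_j(S))$ a list of at most three subsets of $S$ such that
\begin{itemize}
\item[(i)] the list covers every walk in $G[S]$ of length at most $2^j$,
\item[(ii)] the $\mu_j$-values of the sets sum to at most $(1+2/q)\mu_j(S)$, and
\item[(iii)] each set has $\mu_j$-value at most $\frac23\mu_j(S)$, or is marked as a cluster and satisfies (C2).
\end{itemize}
\end{lem}

\begin{lem}\label{lem:bounded}
If all lengths are at least one, all distances less than $4n^4$ can be computed at expected cost $\tO(N)$.
\end{lem}
\begin{proof}
We construct $\C_0,\dots,\C_{J-1}$ in turn. For $\C_j$, start with the list $(V)$. In each round, replace every unmarked set by its list from Lemma~\ref{lem:split}, and discard empty sets. By (iii), only clusters remain after $h$ rounds, and by (i) they form a cover. By (ii),
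\[
\mu_{j+1}(V)=\sum_{C\in\C_j}\mu_j(C)\le(1+2/q)^h\mu_j(V)\le \mathrm{e}^{1/J}\mu_j(V).
\]
Thus $\mu_j(V)\le \mathrm{e}^{j/J}N\le3N$ for all $j\le J$, and each round has expected cost $\tO(N)$. Finally, apply Lemma~\ref{lem:scan} with $j=J$ and $S=V$.
\end{proof}

\subsection{Arbitrary lengths}

From now on the lengths are arbitrary nonnegative reals. Lemma~\ref{lem:bounded} computes reachable sets in induced subgraphs of $G_{\le\lambda}$. The argument for Lemma~\ref{lem:split} then gives the following; see again Appendix~\ref{app:split}.

\begin{lem}\label{lem:scc}
The strong components of $G_{\le\lambda}$ can be listed in topological order at expected cost $\tO(N)$.
\end{lem}

We will derive sweep orders from approximate distances. Suppose that all values of $\hat\delta-\delta$ lie in an interval of length $\sigma$. To \emph{group by $\hat\delta$ with tolerance $\sigma$}, sort the vertices by $\hat\delta$ and cut wherever consecutive values differ by more than $\sigma$. If $\delta(u)\le\delta(v)$, then $\hat\delta(u)\le\hat\delta(v)+\sigma$. Also, $\hat\delta$ varies by at most $(N-1)\sigma$ in a group. Hence:
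\begin{itemize}
\item[(G1)] if $\delta(u)\le\delta(v)$, then $v$ is not in an earlier group than $u$;
\item[(G2)] within a group, $\delta$ varies by at most $N\sigma$.
\end{itemize}

\begin{theorem}\label{thm:sp}
Let $G$ have at most $n$ vertices and nonnegative lengths, all contained in a given list of $O(n^2)$ numbers. Then all distances can be computed with batch queries of expected total cost $\tO(n)$ and an expected polynomial number of arithmetic operations.
\end{theorem}
\begin{proof}
Choose $\Gamma$ larger than every finite label plus $n$ times the largest listed number. Join all ordered pairs by arcs of length $\Gamma$, replace infinite labels by $\Gamma$, and add $0$ and $\Gamma$ to the list. Finite distances do not change, and the others become at least $\Gamma$. So we may assume that $G$ is complete and all labels are finite.

\emph{The recursion.} It will create \emph{artificial} vertices, whose incident arcs are all known. Let $\omega(S)$ be the number of original vertices in $S$. In each call, $V$, $N$ and $\delta$ refer to the instance of that call. The procedure $\Solve$ works as follows.
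\begin{enumerate}
\item If $\omega(V)=0$, all arcs are known and no query is needed. Otherwise find the least listed $\lambda$ for which $G_{\le\lambda}$ has a strong component $Z$ with $\omega(Z)>\omega(V)/2$. Use binary search and Lemma~\ref{lem:scc}.
\item Form $G'$ by contracting $Z$ to an artificial vertex $z$ with label $\min_Z d$, and by adding arcs of length zero between all pairs inside each other strong component of $G_{\le\lambda}$. Two batch queries give the shortest arcs between $z$ and every other vertex. Call $\Solve$ on $G'$ to get distances $\delta'$, and put $\delta'=\delta'(z)$ on $Z$. If $\lambda=0$, return $\delta'$.
\item Let $\lambda'$ be the largest listed number below $\lambda$, and let $\eta=\lambda/(2N^2)$. Compute the strong components of $G_{\le\lambda'}$. Group $V$ by $\delta'$ with tolerance $N\lambda$. Sweep the groups, handling a group $Q$ as follows.
\begin{enumerate}
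\item Compute the distances $\hat\delta$ in $G[Q]$ from the current labels, with every arc lengthened by $\eta$.
\item Group $Q$ by $\hat\delta$ with tolerance $N\eta$. Intersect each subgroup with the strong components of $G_{\le\lambda'}$, taken in topological order. Call the nonempty intersections \emph{pieces}.
\item Sweep the pieces, subgroup after subgroup. Handle a piece by calling $\Solve$ on the subgraph it induces and storing the result as its labels.
\end{enumerate}
\end{enumerate}

\emph{Correctness.} A shortest path in $G'$ can be chosen to visit each strong component $C$ of $G_{\le\lambda}$ in at most one stretch. Crossing $C$ in $G$ costs at most $|C|\lambda$. Therefore
\[
\delta'\le\delta\le\delta'+N\lambda .
\]
This settles the case $\lambda=0$ and justifies the first grouping.

By (G1), tight arcs never lead to an earlier group. Suppose that all earlier groups have correct labels when $Q$ is reached. Then every shortest path to a vertex of $Q$ ends with a segment in $Q$ whose first label is correct. It follows that $\delta\le\hat\delta\le\delta+N\eta$ on $Q$, and that the least label $t$ in $Q$ equals $\min_Q\delta$. By (G2),
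\[
(\hat\delta-t)/\eta\le(N^2\lambda+N\eta)/\eta=2N^4+N<4n^4 .
\]
So Lemma~\ref{lem:bounded} carries out step 3(a), after we subtract $t$ from the labels and divide labels and lengths by $\eta$.

Within a subgroup, $\delta$ varies by at most $N^2\eta<\lambda$. A tight arc inside a subgroup therefore belongs to $G_{\le\lambda'}$. Together with (G1), this shows that tight arcs never lead to an earlier piece. Hence step 3(c) makes all labels in $Q$ correct.

\emph{Cost.} Every recursive call has at most half as many original vertices as its parent. For $G'$ this follows from the choice of $Z$, and for the pieces from the minimality of $\lambda$. So the depth is $O(\log n)$, and each instance has $O(\log n)$ artificial vertices. Apart from recursion, a call thus has expected cost $\tO(\omega(V))$. It remains to show that each original vertex $v$ occurs in $O(\log n)$ calls, although it may be passed both to $G'$ and to a piece.

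In a given call, let $A$ be the strong component of $v$ in $G_{\le0}$, and put
\[
g=\log_2\bigl(\omega(V)/\omega(A)\bigr)\ge0 .
\]
We prove by induction that $v$ occurs at most $2g+1$ times in this call and its descendants. Let $C$ be the strong component of $v$ in $G_{\le\lambda}$. If $v$ is passed to $G'$, then $C$ is strongly connected there by arcs of length zero. So the value of $g$ in $G'$ satisfies
\[
g'\le\log_2\bigl(\omega(V)/\omega(C)\bigr)-1\le g-1 .
\]
If $v$ is passed to a piece, that piece is contained in $C$. It also contains $A$, because $\delta$ is constant on $A$, so that (G1) keeps $A$ together, and $A$ lies in one strong component of $G_{\le\lambda'}$. So the value of $g$ in the piece satisfies
\[
g''\le\log_2\bigl(\omega(C)/\omega(A)\bigr)\qquad\text{and}\qquad g''\le g-1 .
\]
The bound follows if $v$ is passed on at most once. If it is passed on twice, then $g'+g''\le g-1$, and $1+(2g'+1)+(2g''+1)\le2g+1$. Since $g\le\log_2n$ initially, the total expected cost is $\tO(n)$. There are polynomially many calls, each with an expected polynomial number of arithmetic operations.
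\end{proof}

We can now prove the main result.

\begin{theorem}\label{thm:main}
There is a randomized strongly polynomial algorithm that, for arbitrary real costs, finds all $k$ for which $(P_{=k})$ is feasible and an optimal solution for each of them. It makes $\tO(nr)$ independence queries in expectation.
\end{theorem}
\begin{proof}
Compute a $c_1$-minimum basis $X_0$ and a $c_2$-minimum basis $Y_0$ greedily, and let $k_0=|X_0\cap Y_0|$. The triple $(X_0,Y_0,0)$ is extreme. By Lemma~\ref{lem:aug}, at most $r$ augmentations solve all feasible problems with $k\ge k_0$.

Every arc length in $D$ is among the numbers $|w_i(e)-w_i(f)|$, so Theorem~\ref{thm:sp} gives the dual update. For the primal update, compute the distances from $Y\setminus X$ in $D_{\le0}$, and obtain predecessors with one more batch query. By Lemma~\ref{lem:batch}, an augmentation takes $\tO(n)$ independence queries.

For $k<k_0$ we follow~\cite{LPT} and replace $\M_2$, $c_2$ and $Y_0$ by the dual matroid, $-c_2$ and $E\setminus Y_0$. This turns intersection size $k$ into $r_1-k$. The exchange pairs of $E\setminus Y$ in the dual are the reversed exchange pairs of $Y$ in $\M_2$. So Lemma~\ref{lem:batch} still applies with the oracle for $\M_2$.

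The values of $p$ are integer combinations of the costs, and an augmentation multiplies $\|p\|_\infty+\|c_1\|_\infty+\|c_2\|_\infty$ by at most $O(n)$. For rational input, all numbers therefore have polynomial size.
\end{proof}

\section{A matching lower bound}\label{sec:lower}

As in~\cite{Har,BMNT}, we give one matroid to each of two players and count the bits they exchange. We use the theorem of Kalyanasundaram and Schnitger~\cite{KS}: deciding with probability at least $2/3$ whether two subsets of a $u$-element set are disjoint requires $\Omega(u)$ bits, even with shared randomness. Our instance tests a different block of the two subsets at each odd value of $k$.

\begin{theorem}\label{thm:lower}
Let $r\ge2$ be even and $n\ge3r$. An algorithm that finds the optimal values of all problems $(P_{=k})$ with probability at least $2/3$ needs $\Omega(nr)$ independence queries, or $\Omega(nr/\log r)$ rank queries. This holds for integer costs of absolute value at most $2r+1$.
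\end{theorem}
\begin{proof}
Let $m=r/2$. The ground set consists of elements $a_i,a_i',b_i,b_i'$ for $i\in[m]$ and a set $T$ of $n-4m\ge n/3$ further elements. For every $v\in T$, Alice holds a set $A_v\subseteq[m]$ and Bob holds a set $B_v\subseteq[m]$.

In $\M_1$, the $b_i$ are loops and the $b_i'$ are coloops. The other elements form a transversal matroid with slots $1,\dots,m$. The elements $a_i$ and $a_i'$ fit only slot $i$, and $v\in T$ fits the slots in $A_v$. Define $\M_2$ symmetrically, exchanging the letters $a$ and $b$ and using the sets $B_v$. Both matroids have rank $r$. Put
\[
c_1(a_i)=c_2(b_i)=1-4i,\qquad c_1(a_i')=c_2(b_i')=1+4i,
\]
and let all other costs be zero. Fix $j\in[m]$. We show that the optimal value of $(P_{=2j-1})$ reveals whether $j\in A_v\cap B_v$ for some $v$.

For bases $X,Y$, fix an assignment of their elements to the $2m$ slots. The set $X\cap Y$ consists of the primed elements that occupy a slot and of the \emph{shared} elements of $T$, which occupy a slot in each matroid. Consequently,
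\[
\Phi(X,Y):=c_1(X)+c_2(Y)-8j|X\cap Y|+8jm
\]
is the sum of the following charges over all $2m$ slots:
\begin{center}
\begin{tabular}{lcccc}
\toprule
Element in slot $i$ & $a_i$ or $b_i$ & $a_i'$ or $b_i'$ & shared $v\in T$ & unshared $v\in T$\\
Charge & $1+4(j-i)$ & $1+4(i-j)$ & $0$ & $4j$\\
\bottomrule
\end{tabular}
\end{center}
Define the \emph{excess} of slot $i$ as its charge minus $1-4|i-j|$. A slot whose element is not in $T$ has nonnegative excess. Slot $j$ with a shared element of $T$ has excess $-1$. Every other slot with an element of $T$ has excess at least $3$.

Consider the pair that uses primed elements in the slots $i<j$, unprimed elements in the slots $i>j$, and $a_j'$ and $b_j$ in the two slots $j$. Its intersection has size $2j-1$ and its total excess is zero. Its cost $\tau_j$ depends only on $j$ and $m$. If no $v$ has $j\in A_v\cap B_v$, each shared element of $T$ contributes at least $-1+3$, so every pair has nonnegative total excess. Then $\tau_j$ is the optimal value. If some $v$ has $j\in A_v\cap B_v$, putting $v$ in both slots $j$ keeps the intersection size and gives cost $\tau_j-2$.

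The optimal values thus decide whether $\{(v,j):j\in A_v\}$ and $\{(v,j):j\in B_v\}$ are disjoint. Their universe has size $|T|m\ge nr/6$. Alice can answer queries to $\M_1$ and Bob queries to $\M_2$. They can therefore simulate the algorithm with one bit per independence query and $O(\log r)$ bits per rank query.
\end{proof}

By Markov's inequality, the bound also holds for the expected number of queries of an algorithm that is always correct. So Theorem~\ref{thm:main} is optimal up to logarithmic factors.

\section{A scaling algorithm for a single value of $k$}\label{sec:single}

In this section the costs are integers. We follow the scaling scheme of Fujishige and Zhang~\cite{FZ} and Shigeno and Iwata~\cite{SI}, in which an auction makes two bases nearly equal and augmentations do the rest. Our auction rounds are close to those of Huang and Kobayashi~\cite{HK} and Terao~\cite{Ter}. The improvement comes from the cheaper augmentations.

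\subsection{Reduction to a cheapest common basis}

Assume $0\le k\le\min\{r_1,r_2\}$. We first turn each inequality problem into that of finding a cheapest common independent set of a prescribed size $\rho\le2r$ in two matroids $\N_1,\N_2$.

For $(P_{\le k})$ we use the construction of~\cite{LPT}. On two copies of $E$, with costs $c_1$ and $c_2$, let $\N_1=\M_1\oplus\M_2$. A set is independent in $\N_2$ if it contains both copies of at most $k$ elements. Here $\rho=r_1+r_2$.

For $(P_{\ge k})$ we adapt their polymatroidal flow network. Take copies $E_X,E_Y,E_Z$ of $E$ with costs $c_1,c_2,c_1+c_2$. Let $\N_1$ be the direct sum of $\M_1$ on $E_X\cup E_Z$, with corresponding copies parallel, and the uniform matroid of rank $r_2-k$ on $E_Y$. Let $\N_2$ consist in the same way of $\M_2$ on $E_Y\cup E_Z$ and the uniform matroid of rank $r_1-k$ on $E_X$. A common independent set of size $\rho=r_1+r_2-k$ is the same as a pair of bases with $k$ designated common elements.

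In either case, shift the costs into $[0,4W]$. Add $\rho$ dummy coloops of cost $4\rho W+1$ to both matroids and truncate to rank $\rho$. There are now at most $5n$ elements, and the dummies form a common basis. A cheapest common basis contains no dummy exactly when the problem is feasible, and then it is an optimal solution. Each query to $\N_i$ needs $O(1)$ queries of the same type to $\M_1$ and $\M_2$.

\paragraph{The equality constraint.}
The following argument is in the spirit of V\'egh's algorithm, reported in~\cite{IT}. Let $X_0,Y_0,k_0$ be as in the proof of Theorem~\ref{thm:main}. Solve $(P_{\ge k})$ if $k\ge k_0$, and $(P_{\le k})$ otherwise. We are done if this problem is infeasible or if its solution $(X,Y)$ has $|X\cap Y|=k$.

Otherwise every single exchange in $X$ or $Y$ keeps the pair feasible, so both are cheapest bases by (F1). By symmetric exchange, each $e\in X\setminus X_0$ can replace in $X_0$ an element of $X_0\setminus X$ of the same cost. Binary search finds one, as a most expensive neighbor of $e$ in $X_0\setminus X$. In this way we transform $X_0$ into $X$, and then $Y_0$ into $Y$, through cheapest bases and with $O(r\log n)$ queries. Each step changes the intersection size by at most one, so some intermediate pair solves $(P_{=k})$.

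\subsection{The algorithm}

A \emph{certificate} for an integer cost vector $c$ consists of integer vectors $w_1,w_2$ with
\begin{equation}\label{eq:split}
c-1\le w_1+w_2\le c
\end{equation}
and a set $B$ that is a $w_i$-minimum basis of $\N_i$ for $i=1,2$. Every common basis $B'$ then satisfies $c(B)\le c(B')+\rho$.

Suppose we have a certificate $(B,\bar w_1,\bar w_2)$ for $\lfloor c/2\rfloor$ and want one for $c$. Put $a=2\bar w_1$ and $b=c-a$. Then $B$ is $a$-minimum in $\N_1$. Since $0\le b-2\bar w_2\le3$, we also have $b(B)\le b(Y)+3\rho$ for every basis $Y$ of $\N_2$.

Start with $w_1=a$, $w_2=b$ and corresponding minimum bases $X,Y$. We will only raise $w_1$, and we write $\pi=w_1-a$. Fix an integer $L\ge1$, and call $e$ \emph{frozen} if $\pi(e)=L$.

\paragraph{Offers.}
To \emph{offer} a non-frozen element $e\notin Y$, first set $w_2(e):=c(e)-w_1(e)-1$. Let $f$ be a $w_2$-heaviest element of the circuit in $Y+e$. If $w_2(f)>w_2(e)$, replace $Y$ by $Y-f+e$; the offer is \emph{accepted}. Otherwise raise $w_1(e)$ by one; the offer is \emph{rejected}.

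An offer takes $O(\log n)$ queries and does not raise $w_2$. It preserves~\eqref{eq:split} and the bounds $w_1\le a+L$ and $w_2\ge b-L$. By (F3), $Y$ stays $w_2$-minimum. An accepted offer lowers $w_2(Y)$ by at least one, and $w_2(Y)$ can drop by at most $\rho L$ in total.

\begin{lem}\label{lem:frozen}
If $X$ is $w_1$-minimum and $\pi=0$ on $Y\setminus X$, then $X\setminus Y$ contains at most $4\rho/L$ frozen elements.
\end{lem}
\begin{proof}
From $w_1(X)\le w_1(B)$ and $a(B)\le a(X)$ we get $\pi(X)\le\pi(B)$. By~\eqref{eq:split},
\[
b(Y)-\pi(Y)-\rho\le w_2(Y)\le w_2(B)\le b(B)-\pi(B)\le b(Y)+3\rho-\pi(B).
\]
Hence $\pi(X\setminus Y)=\pi(X)-\pi(Y)\le4\rho$.
\end{proof}

\paragraph{Auction rounds.}
Let $X^\circ,Y^\circ,w_1^\circ$ be the values at the start of a round. The round has two steps.
\begin{enumerate}
\item Offer every non-frozen element of $X^\circ\setminus Y^\circ$. Let $F$ be the set of those rejected.
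\item For each $e\notin X^\circ$ in turn, let $f$ be a $w_1$-heaviest element of the circuit in $X+e$. If $w_1(f)>w_1(e)$, do the following. If $e\in Y$ or $e$ is frozen, replace $X$ by $X-f+e$. Otherwise offer $e$, and make this replacement if the offer is accepted.
\end{enumerate}

\begin{lem}\label{lem:auction}
A round takes $O(n\log n)$ independence queries and ends with $X$ being $w_1$-minimum. After at most $L^2$ rounds, $|X\setminus Y|\le12\rho/L$.
\end{lem}
\begin{proof}
A round makes $O(n)$ binary searches. During step 2, $X$ remains $w_1^\circ$-minimum, and $w_1=w_1^\circ$ on $X\setminus F$. Indeed, while this holds, (F1) shows that $w_1(f)>w_1(e)$ forces
\[
f\in F,\qquad w_1^\circ(f)=w_1^\circ(e),\qquad w_1(f)=w_1(e)+1,
\]
so a replacement preserves both properties. If $e$ is rejected, it becomes as heavy as $f$. Thus the element left out is always a heaviest one of its circuit under the final weights of the round. By (F3), $X$ is $w_1$-minimum at the end.

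Elements that enter $Y$ are in $X$ or enter it at the same time. Elements that leave $X$ are in $F$, hence not in $Y$. So $Y\setminus X$ never gains an element. Its elements have therefore never been offered, and Lemma~\ref{lem:frozen} applies between rounds.

Consider $\Psi=w_1(X)-w_2(Y)-|Y\setminus X|$. None of its three terms decreases from round to round, and together they grow by at most $\rho L+\rho L+\rho\le3\rho L$. An element offered in step 1 adds at least one to $\Psi$ in each of these cases:
\begin{itemize}
\item it is accepted, or replaced by an accepted element, which lowers $w_2(Y)$;
\item it is rejected and stays in $X$, which raises $w_1(X)$;
\item it is replaced by an element already in $Y$, which lowers $|Y\setminus X|$.
\end{itemize}
In the remaining case it is replaced by a frozen element, which ends the round in $X\setminus Y$. Applying Lemma~\ref{lem:frozen} at both ends of the round shows that $\Psi$ grows by at least $|X^\circ\setminus Y^\circ|-8\rho/L$. So at most $3L^2/4$ rounds can start with $|X^\circ\setminus Y^\circ|>12\rho/L$.
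\end{proof}

\begin{theorem}\label{thm:single}
For integer costs bounded by $W$, each of $(P_{=k})$, $(P_{\le k})$ and $(P_{\ge k})$ can be solved in expected polynomial time with $\tO(nr^{2/3}\log W)$ independence queries, or with $\tO(n\sqrt r\log W)$ rank queries, in expectation.
\end{theorem}
\begin{proof}
Multiply the costs of the common basis problem by $\rho+1$, so that a certificate proves optimality. The dummy basis with $w_1=w_2=0$ is a certificate for the zero vector. It therefore suffices to pass $O(\log(rW))$ times from $\lfloor c/2\rfloor$ to $c$.

In each of these phases, run the auction with $L=\lceil\rho^{1/3}\rceil$. Afterwards $(X,Y,0)$ is extreme for the costs $w_1,w_2$. A common basis exists, so $O(\rho/L)$ augmentations reach $X=Y$. They keep both weight vectors integral and do not change their sum. The result is a certificate for $c$. The phase takes $\tO(nL^2+n\rho/L)=\tO(nr^{2/3})$ queries.

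With a rank oracle we use the sequential auction of~\cite{SI,Tu}. As long as $X\setminus Y$ has a non-frozen element $e$, offer it. If it is rejected, find a $w_1$-lightest $g$ for which $X-e+g$ is a basis, by binary search on the ranks of sets $(X-e)\cup Q$. Exchange $e$ for $g$ if $w_1(g)<w_1(e)$. This keeps $X$ minimum, by (F3) in the dual matroid, and adds nothing to $Y\setminus X$. There are at most $\rho L$ accepted and $O(nL)$ rejected offers. At the end $|X\setminus Y|\le4\rho/L$ by Lemma~\ref{lem:frozen}. A phase now takes $\tO(nL+n\rho/L)$ queries, and we choose $L=\lceil\sqrt\rho\,\rceil$.
\end{proof}

\section{Recoverable robust bases and matroid intersection -- two applications}\label{sec:app}

In the recoverable robust matroid basis problem, one chooses a basis and may exchange a bounded number of its elements once the second-stage costs are known. Under interval uncertainty this is $(P_{\ge k})$ with $\M_1=\M_2$~\cite{LPT}. The variant $(P^\triangle)$ of~\cite{LPT} drops the bound and adds an arbitrary penalty $C(|X\triangle Y|)$ to the objective.

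\begin{cor}
Both problems can be solved in expected strongly polynomial time with $\tO(nr)$ independence queries. For integer costs, the first can also be solved with $\tO(nr^{2/3}\log W)$ independence queries. If $(P^\triangle)$ is posed for two matroids, it requires $\Omega(nr)$ independence queries in the range of Theorem~\ref{thm:lower}.
\end{cor}
\begin{proof}
Since $|X\triangle Y|=r_1+r_2-2|X\cap Y|$, the upper bounds follow from Theorems~\ref{thm:main} and~\ref{thm:single}. In the instance of Theorem~\ref{thm:lower}, give intersection size $2j-1$ the penalty $-\tau_j$ for $j\in[m]$, and give all other sizes a large penalty. The optimum is zero if the players' sets are disjoint and negative otherwise.
\end{proof}

\begin{cor}
Let $r\ge1$ be the largest size of a common independent set of two matroids. A common independent set of maximum weight can be found within the bounds of Theorem~\ref{thm:main} for real weights and of Theorem~\ref{thm:single} for integer weights. In particular, one of maximum size can be found with $\tO(nr^{2/3})$ independence queries.
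\end{cor}
\begin{proof}
A maximal common independent set can be found with $O(n)$ queries, and its size $s$ satisfies $r/2\le s\le r$. Add $2s$ coloops of weight zero to both matroids and truncate them to rank $2s$. Then solve $(P_{=2s})$, with the negated weights as $c_1$ and with $c_2=0$.
\end{proof}

It remains open whether $\tO(n\sqrt r\log W)$ independence queries suffice for a single $k$. By the proof of Theorem~\ref{thm:single}, it would be enough to obtain the outcome of Lemma~\ref{lem:auction} with $\tO(nL)$ queries.

\appendix

\section{Proofs of Lemmas~\ref{lem:split} and~\ref{lem:scc}}\label{app:split}

We estimate ball sizes by sampling as in~\cite{BNW}, use balls around many vertices at once as in~\cite{Schudy,ABC}, and let the parts overlap in thin shells as in~\cite{Li,HJS1}.

\begin{proof}[Proof of Lemma~\ref{lem:split}]
Put $\theta=2^j$, $R=\Lambda\theta/4$ and $\mu=\mu_j/\mu_j(S)$. Let $B^+(A,t)$ be the set of vertices at distance at most $t$ from $A$ in $G_j[S]$, and define $B^-(A,t)$ in the reverse digraph. One application of Lemma~\ref{lem:scan} gives these balls for one set $A$, one sign and all $t\le2R$. We first find one of the following:
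\begin{itemize}
\item[(a)] a vertex $x$ with $\mu(B^+(x,R))\ge\frac13$ and $\mu(B^-(x,R))\ge\frac13$;
\item[(b)] a set $A$, a sign and a radius $t\le R-q\theta$ with $\mu(B^\pm(A,t))\ge\frac13$ and $\mu(B^\pm(A,t+q\theta))\le\frac23$.
\end{itemize}

Sample $O(\log n)$ vertices independently according to $\mu$, and compute both balls of radius $R$ around each. Since $s\in B^+(v,R)$ if and only if $v\in B^-(s,R)$, this gives estimates of $\mu(B^+(v,R))$, and likewise of $\mu(B^-(v,R))$, for all $v$. By Hoeffding's inequality, with probability at least $\frac12$ all errors are at most $\frac16$. Assume that this is so.

A vertex whose two estimates exceed $\frac12$ satisfies (a). If there is none, then for one sign, say $+$, the vertices with estimate at most $\frac12$ form a set $A$ with $\mu(A)\ge\frac12$. Each $v\in A$ has $\mu(B^+(v,R))\le\frac23$. Start with $t=0$. While $\mu(B^+(A,t+q\theta))>\frac23$, increase $t$ by $q\theta$, split $A$ into two halves by cardinality, and keep a half whose ball of radius $t$ has measure at least $\frac13$. Such a half exists because the ball of a union is the union of the balls. After $\lceil\log_2n\rceil$ halvings, $A$ would be a single vertex, and $t+q\theta\le R$ holds up to that point. So the loop stops by then, with (b).

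An attempt uses Lemma~\ref{lem:scan} $O(\log n)$ times. Its outcome can be checked exactly, and we sample again if it fails. The expected cost is $\tO(\mu_j(S))$.

Among any $q$ consecutive shells $B^\pm(A,t'+\theta)\setminus B^\pm(A,t')$, where $t'=t,t+\theta,\dots,t+(q-1)\theta$, one has measure at most $1/q$. Write $P\subseteq P'$ for the two balls bounding such a shell if the sign is $+$, and $Q\subseteq Q'$ if it is $-$. A walk in $G[S]$ of length at most $\theta$ stays in $P'$ from its first visit to $P$ on. It lies in $Q'$ up to its last visit to $Q$.

In case (b), return $(S\setminus P,\,P')$ or $(Q',\,S\setminus Q)$, according to the sign. This list covers all such walks. Both sets have measure at most $\frac23$, and they overlap only in the shell.

In case (a), choose shells of both signs with $A=\{x\}$ and $t=R$, and return
\[
(S\setminus P,\quad P'\cap Q',\quad P'\setminus Q).
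\]
Cutting a walk before its first visit to $P$, and the remainder after its last visit to $Q$, proves (i). The measures sum to at most $1+\mu(P'\setminus P)+\mu(Q'\setminus Q)\le1+2/q$. The first and third sets have measure at most $\frac23$. Any two vertices of the middle set are joined through $x$ by a walk in $G_j$ of length at most $2(R+q\theta)\le\Lambda\theta$. So the middle set satisfies (C2), and we mark it as a cluster.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:scc}]
Run the procedure above in $H=G_{\le\lambda}[S]$, with $\mu$ uniform on $S$. Replace $B^+(A,t)$ by the set reachable from $A$, and $B^-(A,t)$ by the set that reaches $A$, for every $t$. Lemma~\ref{lem:bounded} computes each such set at expected cost $\tO(|S|)$. Now $P=P'$ and $Q=Q'$. The list is therefore a partition of $S$ in which no arc leads to an earlier part. The marked set, if any, is the strong component of $x$, and the other sets have size at most $\frac23|S|$. Starting from $S=V$ and recursing on the nonempty unmarked sets gives all strong components in topological order after $O(\log n)$ rounds.
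\end{proof}

\end{document}
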